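# Area-rigid metrics on simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked which closed manifolds carry a metric whose areas and scalar curvature cannot be increased at the same time. We show that a closed simply connected manifold of dimension at least five admits an area-rigid metric if and only if it admits a metric of positive scalar curvature. The main step is the construction of a Riemannian ball that is rigid inside every closed spin manifold of positive scalar curvature containing it. For this we replace the variable potential of a Callias operator, which areas do not control, by a chain of coupled Dirac operators with constant potentials.

***Keywords:*** scalar curvature rigidity · area non-increasing maps · Dirac operator · surgery

## 1 Introduction and main results

Llarull [Ll] proved that the areas and the scalar curvature of the round sphere cannot both be increased. Goette and Semmelmann obtained the same conclusion for manifolds with non-negative curvature operator and non-zero Euler characteristic [GS1], and for Kähler metrics of non-negative Ricci curvature [GS2]. Tony [To] extended the first of these results to the higher mapping degree, and Riedler and Tony [RT] described the equality case. Further rigid examples are due to Bettiol and Goodman in dimension four [BG], and to Cecchini, Lockman, Tony and Zeidler among symmetric spaces [CLTZ].

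These theorems start from metrics with special curvature, so they apply to few manifolds. Gromov [Gr, Problem C] asked which manifolds admit extremal or rigid metrics at all (see also [Li]). We answer this for area-rigidity of simply connected manifolds of dimension at least five.

Let $N$ be a closed connected oriented Riemannian $n$-manifold. A *competitor* is a smooth area non-increasing map $f\colon M\to N$ of non-zero degree, defined on a closed connected oriented Riemannian $n$-manifold, with
$$w_2(M)=f^*w_2(N)\qquad\text{and}\qquad \operatorname{scal}_M\ge \operatorname{scal}_N\circ f .$$
We call $N$ *area-rigid* if every competitor is an isometry.

**Theorem A.** *For a closed simply connected manifold $N$ of dimension $n\ge5$, the following are equivalent:*

1. *$N$ admits an area-rigid metric.*
2. *$N$ admits an area-rigid metric of positive scalar curvature.*
3. *$N$ admits a metric of positive scalar curvature.*

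By [GL] and [St], these conditions hold exactly if $N$ is non-spin or has vanishing Hitchin invariant. In particular, every simply connected closed manifold of dimension 5, 6 or 7 has an area-rigid metric. So does every exotic sphere with vanishing Hitchin invariant.

Two ingredients of the proof hold for arbitrary fundamental groups.

**Theorem B** (Theorem 3.1)**.** *For $n\ge5$ there is a rotationally symmetric $n$-ball $B$ of positive scalar curvature with the following property. If a closed connected spin $n$-manifold of positive scalar curvature contains $B$ isometrically, then every competitor has an isometric section over a fixed smaller ball.*

**Theorem C.** *Let $(N,g)$ be closed and connected of dimension $n\ge3$. If $\operatorname{scal}_g$ is negative somewhere, there is a metric $g'$ with $\Lambda^2g'>\Lambda^2g$ and $\operatorname{scal}_{g'}>\operatorname{scal}_g$ everywhere.*

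Our arguments use $\dim M=\dim N$. We make no claim about maps of non-zero higher degree from manifolds of larger dimension.

### 1.1 Outline of the proof of Theorem A

The usual way to confine a harmonic spinor to a region is a Callias potential that grows towards its boundary, as in [CZ]. The derivative of such a potential involves $|df|$, which is not bounded in terms of areas.

We therefore use many copies of the twisted spinor bundle, each with a constant potential $\Lambda_j$, where $\Lambda_j\to\infty$. Consecutive copies are coupled by pulled back forms of degree at least two. Along a neck of finite length, the couplings pass the extremal spinor from each copy to the next without any loss in the Schrödinger–Lichnerowicz formula. Only the last copy produces an error, and this error is exponentially small. As in [To], rigidity then follows from a sequence of approximate solutions. In odd dimensions we use spectral flow, following the idea of [LSW].

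Next, we show that equality of the metrics spreads across strictly mean convex hypersurfaces. Finally, a surgery construction gives $N\setminus B$ a metric of positive scalar curvature that is swept out by such hypersurfaces.

### 1.2 Structure

Section 2 fixes conventions and an integral identity. Section 3 proves Theorem B. Section 4 treats the propagation of rigidity, and Section 5 the surgery construction. Theorems C and A are proved in Section 6.

## 2 Preliminaries

In this section, we introduce the coefficient bundles needed for non-spin manifolds and a variant of the Schrödinger–Lichnerowicz formula.

### 2.1 Twisted bundles

A Hermitian bundle *twisted by* an oriented vector bundle $\xi$ is given by transition functions that satisfy the cocycle condition up to the same signs as the local spinor bundles of $\xi$. Over a connected finite complex the following holds:

**(T)** Every even rational cohomology class with positive constant term has a multiple that is the Chern character of a twisted bundle. Two twisted bundles with equal Chern characters have isomorphic multiples.

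This follows from the untwisted case by tensoring with a twisted bundle of constant Chern character. Such a bundle is the product of the spinor bundle with a suitable ordinary bundle.

A twisted bundle $V$ on a manifold is understood to be twisted by the tangent bundle, to have positive rank, and to carry a unitary connection. Let $\|R^V\|$ be the infimum of $\sum|\alpha_i|\,\|A_i\|$ over all expressions $R^V=\sum\alpha_i\otimes A_i$ with decomposable 2-forms $\alpha_i$. Put
$$\operatorname{scal}^V:=\operatorname{scal}-4\|R^V\|.$$
For a competitor $f$, the local spinor bundles of $M$ tensored with $f^*V$ form a Dirac bundle. The contribution of $V$ to its curvature term is bounded by $\|R^V\|\circ f$. On spin manifolds we always take $V$ trivial and flat.

### 2.2 An integral identity

Consider a Dirac bundle over a closed $n$-manifold, with $D^2=\nabla^*\nabla+\mathcal R$. Write $c_i=c(e_i)$ for an orthonormal frame. For a vector field $H=\sum e_i\otimes H_i$ with values in the self-adjoint endomorphisms, define
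$$\mathcal C=\sum_i c_iH_i,\qquad D_H=D-\frac{\mathcal C}{n-1},\qquad Z=\mathcal R+\operatorname{div}H-\sum_iH_i^2+\frac{\mathcal C^*\mathcal C}{n-1}.$$

**Lemma 2.1.** *If $D_Hu=0$, then*
$$\int_M\sum_i\Big|\nabla_iu+H_iu+\frac{c_i\,\mathcal Cu}{n-1}\Big|^2+\langle Zu,u\rangle=0 .$$

*Proof.* The spinors $\zeta_i=\nabla_iu+H_iu+c_iDu$ satisfy $\sum c_i\zeta_i=0$. Hence $\sum|\nabla_iu+H_iu|^2=\sum|\zeta_i|^2+n|Du|^2$. Insert this into the sum of the identities $\int|\nabla u|^2-|Du|^2+\langle\mathcal Ru,u\rangle=0$ and $\int\operatorname{div}\langle Hu,u\rangle=0$. ∎

## 3 A rigid ball

In this section, we prove Theorem B. Put $k=n-1\ge4$. We first choose a small $\delta>0$ depending on $n$, and then a small $\eta>0$ depending on $\delta$. Constants in $O(\cdot)$ and $\gtrsim$ are independent of $\delta$, $\eta$, the competitor, and the integer $J$ below.

### 3.1 The metric and the bundles

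Fix a smooth function $b$ on $[0,\infty)$ with $b=e^{-1/t}$ near $0$, $b'>0$ for $t>0$, and $b=t$ for $t\ge1$. Set
$$\ell=\eta^{-1/4},\qquad h=\eta b,\qquad r(t)=\exp\Big(-\frac1k\int_0^th\Big).$$
The *neck* is $[0,6\ell+1]\times S^k$ with the metric $dt^2+r^2g_{S^k}$. Its slices have mean curvature $h$ with respect to $-\partial_t$, and
$$\operatorname{scal}=\frac{k(k-1)}{r^2}+4\rho,\qquad \rho=\frac{h'}2-\frac{(k+1)h^2}{4k}.$$
Note that $h=O(\eta^{3/4})$, that $r\to1$ as $\eta\to0$, and that
$$p:=\frac{h'}2-\frac{3h^2}{2k}\ge\frac{h'}4 .$$
At $t=0$ we attach a *cap*. This is a convex disc of revolution in $\mathbb R^{n+1}$ that meets the unit cylinder to infinite order and has positive principal curvatures in its interior. Let $B(s)$ be the union of the cap and $\{t<s\}$, and let $B$ be the closure of $B(6\ell)$.

**Theorem 3.1.** *Let $\eta$ be sufficiently small. Suppose $N$ contains $B$ isometrically and carries a twisted bundle $V$ that is flat over $B$ and satisfies $\operatorname{scal}^V>0$. Then every competitor $f\colon M\to N$ has an isometric section over $B(\ell)$.*

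We define a map $G\colon N\to S^n$ of degree one. It is the Gauss map on the cap and constant outside $B$. On the neck it is $G(t,z)=(z\sin\theta(t),\cos\theta(t))$. Put $m=-k\cos\theta/(2r)$. We choose $\theta$ with $\theta'=O(1/\ell)$ such that:

- $m=0$ on $[0,3\ell]$, and $m$ increases to $\delta$ on $[3\ell,4\ell]$;
- $m=\delta$ on $[4\ell,5\ell+1]$;
- afterwards $\theta$ increases to $\pi$.

Over the neck we identify $G^*TS^n$ isometrically with $TN$, sending $\partial_\theta$ to $\nu=\partial_t$. The pulled back connection satisfies $\nabla_X\nu=-(2m/k)X$ for $X$ tangent to a slice.

Let $\mathcal S$ be the complex spinor bundle of $TM\oplus(Gf)^*TS^n$, tensored with $f^*V$. It has a grading $\Gamma$ and two anticommuting Clifford actions. The action $c$ of $TM$ is skew-adjoint, and the action $\bar c$ of the second summand is self-adjoint. For an integer $J$ we work on
$$\mathcal S_0\oplus\dots\oplus\mathcal S_J,\qquad \mathcal S_0=\mathcal S,\qquad\mathcal S_j=\mathcal S\oplus\mathcal S\quad(j\ge1),$$
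with projections $\operatorname{pr}_j$. For $j\ge1$ we grade $\mathcal S_j$ by $\Gamma\oplus-\Gamma$. Then $\Phi(u,u')=(\Gamma u',\Gamma u)$ is a parallel odd involution that anticommutes with $c$.

Over the neck, $\mathcal S_j$ is the orthogonal sum of the images of
$$\iota_\sigma u=\tfrac1{\sqrt2}\big(u,\sigma\Gamma\bar c(\nu)u\big),\qquad\sigma=\pm1 .$$
These maps are even, commute with $c$, and satisfy $\Phi\iota_\sigma=\sigma\iota_\sigma\bar c(\nu)$. They are parallel for $t\le3\ell$. We call
$$\mathcal L_\sigma=\mathcal S_0\oplus\iota_\sigma\mathcal S\oplus\dots\oplus\iota_\sigma\mathcal S\cong\mathcal S\otimes\mathbb R^{J+1}$$
the *chain* of sign $\sigma$. The two chains share $\mathcal S_0$.

### 3.2 Fields controlled by areas

At a point over the neck write $df=\tau\otimes\nu+L$, with $L$ tangent to the slice. Choose orthonormal bases $e_0,\dots,e_k$ and $\bar e_1,\dots,\bar e_k$ with $Le_0=0$ and $Le_j=\mu_j\bar e_j$, where $\mu_j\ge0$. Put
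$$\gamma_i=\bar c(\nu)c_i,\qquad\kappa_j=\bar c(\bar e_j)c_j,\qquad x_j=\mu_j\kappa_j .$$
The operators $\gamma_0,\kappa_1,\dots,\kappa_k$ are commuting self-adjoint involutions. All minors of $df$ of order at least two are bounded by one. In particular, the joint spectrum of $x$ lies in
$$\mathcal X=\{x\in\mathbb R^k:|x_ix_j|\le1\text{ for }i\ne j\}.$$

Let $S_a$ denote the elementary symmetric polynomials in $k$ variables, and let $F$ be a linear combination of them. Write $F_0=F$ and $F_j=F|_{x_j=0}$. Define
$$H_i^F=\gamma_iF_i(x),\qquad P_i=\sum_{l\ne i}\tau_l\,c_ic_l\,(q_i)_l(x),\qquad q=\frac{S_1}{2(k-1)}+\frac{S_2}{(k-1)(k-2)} .$$
Up to sign, $H_i^{S_a}$ is the Clifford action of the form $e^i\wedge\bar c(\nu\wedge\Lambda^aL)$. Likewise $P_i$ is a combination of the actions of $e^i\wedge\tau\wedge\bar c(\Lambda^aL)$. So both fields are smooth and independent of the bases. The operators $H_i^F$ are self-adjoint, and the $P_i$ are skew-adjoint. The field $P$ is uniformly bounded, and so is $H^F$ if $F$ has no linear term.

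The divergence of $c(e^i\wedge\alpha)$ is $c(d^\nabla\alpha)$. Using $r'/r=-h/k$ and the formula for $\nabla\nu$, we get for a function $a(t)$
$$\operatorname{div}(aH^F)=\sum_i\tau_i\gamma_i\Big(a'F-\frac hk\,a\,\mathsf EF\Big)_i-\frac{2m}k\,a\sum_{j\ge1}x_jF_j, \tag{3.1}$$
where $\mathsf E=\sum x_j\partial_j$. On $\{t\le3\ell\}$ we also have $\operatorname{div}(aP)=0$, because $dt\wedge dt=0$.

Llarull's formula for the curvature term, together with $\operatorname{scal}_M\ge\operatorname{scal}_N\circ f$, gives
$$\mathcal R\ge\rho+\frac{k-1}km^2+\frac{\sin^2\theta}{2r^2}\sum_{i<j}(1-x_ix_j)-\frac1k\Big(m'-\frac{hm}k\Big)\sum_i\tau_i\gamma_i(S_1)_i . \tag{3.2}$$

Write $\mathbf 1=(1,\dots,1)$ and $d(x)=\min(1,\sum|1-x_j|)$. Near $\mathbf1$ in $\mathcal X$, the numbers $-\log x_j$ have non-negative pairwise sums. Hence their sum is $\gtrsim d(x)$. It follows that
$$\sum_{i<j}(1-x_ix_j)\gtrsim\min\big(d(x),d(-x)\big)\quad\text{on }\mathcal X. \tag{3.3}$$

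The part of $Z$ that is quadratic in $H^F$ equals
$$\beta(F)=\frac1k\Big(\sum_{i=0}^kF_i\Big)^2-\sum_{i=0}^kF_i^2 .$$

**Lemma 3.2.** *There is an $F$ without linear term such that $F(\mathbf1)=0$ and $F_j(\mathbf 1)=-1$ for $j\ge1$, and such that $F^\lambda=\lambda F+(1-\lambda)F(0)$ satisfies*
$$\beta(F^\lambda)\gtrsim d(x)+1-\lambda,\qquad-\sum_iF^\lambda_i\gtrsim1$$
*on $\mathcal X$ for all $\lambda\in[0,1]$.*

*Proof.* Put $w=1-S_k$, which lies in $[0,2]$ on $\mathcal X$. Then
$$\beta(S_k-1)=2w-(1-1/k)w^2\ge 2w/k.$$
This is $\gtrsim d$ near $\mathbf1$. It is bounded below away from the points of $\{\pm1\}^k$ with an even number of minus signs.

Define a symmetric multi-affine polynomial $\Theta$ by its value $\Theta^{(a)}$ at the points of $\{\pm1\}^k$ with $a$ minus signs. Take $\Theta^{(a)}=1$ for even $a\ge2$ and $\Theta^{(a)}=0$ otherwise, except for the largest odd $a\le k$. The linear coefficient of $\Theta$ is $2^{-k}\sum\binom ka(1-2a/k)\Theta^{(a)}$, so the remaining value can be chosen to make it vanish. Then all $\Theta_i$ are bounded on $\mathcal X$ and vanish at $\mathbf1$.

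Let $F=S_k-1-\epsilon_0\Theta$. This changes $\beta$ by $O(\epsilon_0d)$. At the even points other than $\mathbf 1$ the change is $2\epsilon_0+O(\epsilon_0^2)$. So for small $\epsilon_0$ we have $\beta(F)\gtrsim d$, $\sum F_i\le-1$ and $F(0)\le-\frac12$.

Finally, $\beta(F(0))=F(0)^2(k+1)/k$, and the polarization of $\beta$ on $F(0)$ and $F$ equals $F(0)\sum F_i/k\gtrsim1$. This gives the claim for all $\lambda$. ∎

We fix this $F$. With $\bar S_a=S_a/\binom ka$, we also put $Y=\frac14(\bar S_2+2\bar S_3+\bar S_4)$. For $j\ge1$,
$$\begin{gathered}Y(\mathbf1)=1,\quad Y_j(\mathbf1)=1-\tfrac3k,\quad\mathsf EY(\mathbf1)=3,\quad q_j(\mathbf1)=1,\quad\mathsf EF(\mathbf 1)=k,\\ Y(-\mathbf1)=Y_j(-\mathbf1)=\mathsf EY(-\mathbf1)=q_j(-\mathbf1)=0 .\end{gathered}\tag{3.4}$$

### 3.3 The coupled operator

Let $\Lambda$ be the diagonal matrix with entries $\Lambda_j=(1+\delta)^j-1$ for $0\le j\le J$. Put
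$$t_0=\ell,\qquad t_j=t_{j-1}+\frac1{\delta(1+\Lambda_j)}.$$
Then $t_j<\ell+\delta^{-2}<2\ell$ for all $j$.

Let $E_0,\dots,E_J$ be the standard basis of $\mathbb R^{J+1}$. Choose a smooth unit vector $v(t)$ that equals $E_0$ for $t\le t_0$ and $E_J$ for $t\ge t_J$. On $[t_{j-1},t_j]$ it turns from $E_{j-1}$ to $E_j$ in their plane, with speed $O(\delta(1+\Lambda_j))$ and independently of $J$. Define
$$Q=1-vv^T,\qquad w=v'+Q\Lambda v,\qquad A=vw^T-wv^T,\qquad\varepsilon(t)=\eta^2e^{-t/\ell}.$$
On $[t_{j-1},t_j]$ the matrix $A$ couples only the indices $j-1$ and $j$, and it is $O(\delta(1+\Lambda_j))$. A direct computation gives
$$Q'+[A,Q]=Q\Lambda vv^T+vv^T\Lambda Q=\Lambda Q+Q\Lambda-2Q\Lambda Q. \tag{3.5}$$

Next we choose a symmetric matrix $K(t)$:

- On $[0,2\ell]$ let $K=\varepsilon Q$.
- On $[2\ell,2\ell+1]$ raise the entry $K_{JJ}$ from $0$ to $\varepsilon$ by a fixed cut-off function.
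- Afterwards let $K=\varepsilon\cdot1$, except that $K_{00}$ rises to $\varepsilon+\delta$ on $[4\ell,5\ell]$ and keeps that form. On this interval we require $\varepsilon\le K_{00}\le\varepsilon+\delta$ and $|K_{00}'|\le\eta^{1/8}K_{00}$.

Let $y=(m-h/2)\cdot1-K$, with two modifications. The entries $y_{jj}$ with $j\ge1$ are multiplied by a cut-off function that is supported in $(1,3\ell)$ and equals one on $[2,3\ell-1]$. The entry $y_{00}$ is cut off to zero on $[5\ell,5\ell+1]$.

Finally, choose $\lambda(t)\in[0,1]$ supported in $(2,3\ell-1)$, with $\lambda=1$ on $[\ell,2\ell+1]$ and
$$|\lambda'|\le\eta^{1/8}(1-\lambda+\eta^2).$$
The bounds on $\lambda'$ and $K_{00}'$ can be met because $\ell\eta^{1/8}\gg\log(1/\eta)$.

Over the neck we set $H=H_++H_-$. Here
$$H_+=H^{F^\lambda}\otimes\Lambda+H^Y\otimes y+P\otimes A$$
acts on $\mathcal L_+$, and $H_-$ is the same expression on $\mathcal L_-$ with $\bar c$ replaced by $-\bar c$.

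For $j\ge1$ and $t\notin(1,3\ell)$, the field on $\mathcal S_j$ is the parallel field $\Lambda_jF(0)\Phi c_i$. We extend it by this formula to all of $M$. On $\mathcal S_0$ we extend by zero. The resulting field is smooth, and $D_H$ is odd and self-adjoint.

### 3.4 The pointwise estimate

**Proposition 3.3.** *There are measurable functions $w_j\ge0$ on $M$, independent of $J$, such that*
$$Z\ge\sum_{j<J}w_j\operatorname{pr}_j-\operatorname{pr}_J .$$
*The function $w_j$ is positive at each of the following points:*

1. *points where $df$ is not an isometry, except possibly over the slice $t=0$;*
2. *points outside the preimage of the closure of $B(t_{j+1})$;*
3. *points over the cap, if $j\ge1$.*

*Proof.* Over the cap and outside $B$ we have $Z=\mathcal R+\Lambda_j^2\beta(F(0))$ on $\mathcal S_j$. Outside $B$, we have $\mathcal R\ge\frac14\operatorname{scal}^V\circ f>0$. Over the cap, $\operatorname{scal}_N=2\|\Lambda^2dG\|_{\rm tr}$, so
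$$4\mathcal R\ge2\|\Lambda^2dG\|_{\rm tr}-2\|\Lambda^2dG\circ\Lambda^2df\|_{\rm tr}\ge0.$$
Over the interior of the cap, equality forces $df$ to be an isometry.

For $t\ge5\ell$, (3.2) gives $\mathcal R\gtrsim\delta^2$. The other terms of $Z$ are non-negative or tend to zero with $\eta$. It remains to treat $0<t\le5\ell$.

*Step 1: reduction to model differentials.* Replace $\mathcal R$ by the right-hand side of (3.2) and write $Z=Z_1+Z_2$. On $\iota_\sigma\mathcal S\subset\mathcal S_j$,
$$Z_1=\frac{\sin^2\theta}{2r^2}\sum_{i<l}(1-x_ix_l)+\Lambda_j^2\,\beta(F^\lambda)(\sigma x),$$
and on $\mathcal S_0$ only the first term is present.

Let $\Pi_\sigma$ be the projection onto $\kappa_1=\dots=\kappa_k=\sigma$. Put $\Pi=\Pi_++\Pi_-$ and $d=d(\mu)$. By (3.3) and Lemma 3.2,
$$Z_1\gtrsim(1+\Lambda_j)^2\,(d\,\Pi+1-\Pi)+\Lambda_j^2\,\big((1-\lambda)+(1-\Pi_\sigma)\big). \tag{3.6}$$
The block of $Z_2$ between $\mathcal S_j$ and $\mathcal S_l$ vanishes for $|j-l|>2$. It is a polynomial in $(\mu,\tau)$ of bounded degree. Both its coefficients and its values on area non-increasing differentials are $O(\delta(1+\Lambda_j)(1+\Lambda_l))$. Thus, for small $\delta$, we have $Z\gtrsim1$ whenever $d\ge\frac12$.

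Suppose $d<\frac12$. For distinct $i,l\ge1$, the area condition gives $\tau_i^2\mu_l^2\le1-\mu_i^2\mu_l^2$ and $|\tau_0|\mu_l\le1$. Hence $\tau_i=O(\sqrt d)$ for $i\ge1$, and $|\tau_0|\le1+O(d)$. We compare $df$ with the *model differential* given by $\mu=\mathbf1$ and $\tau=\bar\tau e^0$, where $\bar\tau\in[-1,1]$ is closest to $\tau_0$.

Conjugation by $\kappa_i$ has the same effect on $Z_2$ as changing the sign of $\tau_i$. So the model value $\bar Z_2$ commutes with all $\kappa_i$, and the terms linear in $\tau_1,\dots,\tau_k$ have zero compression to the image of $\Pi$. Therefore $\Pi(Z_2-\bar Z_2)\Pi$ is of order $d$ and $\Pi Z_2(1-\Pi)$ is of order $\sqrt d$, with the coefficient bounds above.

By the Cauchy–Schwarz inequality, half of the first term of (3.6) absorbs $Z_2-\Pi\bar Z_2\Pi$. It remains to bound $\bar Z_2$ on the image of $\Pi$. For this the second term of (3.6) is still available.

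*Step 2: the model value.* By symmetry we consider only $\Pi_+$. We work on an eigenspace of $\gamma_0$ and put $s=\bar\tau\gamma_0\in[-1,1]$.

By (3.4), the terms of $H_-$ that involve $Y$ or $P$ vanish there, and so do their divergences. Hence the summands $\iota_-\mathcal S$ decouple. On them $\bar Z_2\ge-O(\eta^{1/8}(1+\Lambda_j))$. This is dominated by the second term of (3.6), since $\Lambda_j\ge\delta$. The same argument applies to $\iota_+\mathcal S$ wherever $\lambda=0$.

On $\mathcal L_+$, first take $\lambda=1$. Then $H_0=\gamma_0y$ and $H_i=\gamma_iX$ for $i\ge1$, where
$$X=-\Lambda+(1-3/k)y-sA.$$
The quadratic part of $Z$ is
$$\frac{(y+kX)^T(y+kX)}k-y^2-kX^TX=\frac{k-5}ky^2-\Lambda y-y\Lambda+s[A,y].$$
By (3.1), the divergence is $s(y'-3hy/k-h\Lambda)-2(k-3)my/k$. The curvature term (3.2) contributes $\rho+(k-1)m^2/k-s(m'-hm/k)$. Substituting $y=m-h/2-K$, the sum becomes
$$\begin{aligned}z(s)={}&(1-s)\Big(p+h\Lambda+\frac{2hm}k\Big)+\Lambda K+K\Lambda-s\big(K'+[A,K]\big)\\&+\frac Kk\Big(4m+(k-5)K+(3s+k-5)h\Big).\end{aligned}\tag{3.7}$$

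Where $\lambda<1$, all matrices are diagonal and (3.7) remains exact on $\mathcal S_0$. For $0<\lambda<1$ and $j\ge1$, the $j$-th entry changes by
$$O\big(\eta^{1/8}\Lambda_j(1-\lambda+\eta^2)\big). \tag{3.8}$$

*Step 3: positivity of $z$.* On $(0,\ell]$ we have $z_{00}=(1-s)p$. On $[2,2\ell]$, the identity (3.5) gives
$$z(1)=Q\Big(2\varepsilon\Lambda+\frac\varepsilon\ell+O\big(\varepsilon(\varepsilon+h)\big)\Big)Q .$$
It also gives $K'+[A,K]\ge-O(\varepsilon)(1+\Lambda)$, because $v$ has at most two non-zero entries and these are consecutive. On this interval $\varepsilon\ll h\ll1/\ell$ and $\varepsilon\ll p$. It follows that
$$z(s)\ge(1-s)\frac p2+\frac{\varepsilon}{2\ell}Q+2\varepsilon\,Q\Lambda Q. \tag{3.9}$$

On $[2\ell,4\ell]$ the same bound holds with $Q$ replaced by $1$. The only exception is the entry $z_{JJ}$ on $[2\ell,2\ell+1]$, which is at least $-O(\varepsilon)$. On $[4\ell,5\ell]$, (3.7) gives $z_{00}\ge(1-s)p+\delta K_{00}/k$. The error (3.8) is absorbed by the term $2\varepsilon\Lambda_j$ of (3.9) and the term $\Lambda_j^2(1-\lambda)$ of (3.6).

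This proves the inequality for $Z$. Property (1) holds because $d=0$ and $|\bar\tau|=1$ force $df$ to be an isometry. Property (2) holds because $Q\ge E_jE_j^T$ for $t>t_{j+1}$ and $j<J$. ∎

### 3.5 Proof of Theorem 3.1

*Existence of a kernel.* For even $n$, the graded index of $D_H$ equals that of $D$ on $\mathcal S_0$. By the index theorem this is $\pm2\operatorname{rk}(V)\deg f\neq0$.

Let $n$ be odd. The normalized volume element $\omega$ of the action $\bar c$ is a parallel odd involution. It anticommutes with $c$ and satisfies $\omega\iota_\sigma=\iota_{-\sigma}\omega$. Thus conjugation by $\omega$ exchanges $H_+$ and $H_-$, and $\omega$ anticommutes with $D_H$. So $i\omega D_H$ is a self-adjoint operator on the even sections. On $\mathcal S_0$ it is a zeroth order perturbation of the Dirac operator of $M$ twisted by $f^*(V\otimes G^*\Sigma)$, where $\Sigma$ is the spinor bundle of $S^n$.

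Over the slice $t=0$, the bundle $G^*\Sigma$ splits into the two half spinor bundles of $S^k$. In the summand $\mathcal S_0$, cut $G^*\Sigma$ along this slice and reglue it by $e^{i\alpha}\oplus1$, for $\alpha\in[0,2\pi]$. The connection is a product to infinite order along the slice, and $H$ vanishes there to infinite order on $\mathcal S_0$. We obtain a loop of smooth operators, all of which satisfy Proposition 3.3.

A half spinor bundle of $S^k$ has top Chern character $\pm1$. By the index theorem on $M\times S^1$, the loop has spectral flow $\pm\operatorname{rk}(V)\deg f\neq0$. Hence one of its operators has a kernel.

*The limit $J\to\infty$.* Let $u=(u_0,\dots,u_J)$ be a kernel element of $L^2$-norm one. Suppose $\Lambda_j\ge1$. Since $\Phi D$ is skew-adjoint,
$$\operatorname{Re}\int_M\langle\Phi\,\operatorname{pr}_j\mathcal Cu,u_j\rangle=0.$$
By Lemma 3.2, the $j$-th diagonal block of $-\Phi\mathcal C$ is $\gtrsim\Lambda_j$. The two neighbouring blocks are $O(\delta\Lambda_j)$. For small $\delta$ this gives
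$$\|u_j\|\le\tfrac13\big(\|u_{j-1}\|+\|u_{j+1}\|\big),\qquad u_{J+1}:=0.$$
Downward induction yields $\|u_j\|\le\frac12\|u_{j-1}\|$ whenever $\Lambda_j\ge1$.

For fixed $j$, the equation bounds $u_j$ in $H^1$ independently of $J$. Along a subsequence, all $u_j$ converge in $L^2$, and the parameter $\alpha$ converges if $n$ is odd. By the geometric decay, the limit $u$ is non-zero and $\|u_J\|\to0$. Lemma 2.1 and Proposition 3.3 now give
$$\nabla_iu=-H_iu-\frac{c_i\,\mathcal Cu}{k},\qquad w_ju_j=0\ \text{ almost everywhere, for all }j. \tag{3.10}$$

Choose $j$ with $u_j\ne0$. By property (2), $u_j$ is non-zero at some point of a component $M'$ of $f^{-1}(B(t_{j+2}))$. There (3.10) is a closed linear system for $(u_0,\dots,u_{j+2})$, so this section vanishes nowhere on $M'$. By property (1), $df$ is an isometry on $M'$ away from the preimage of the slice $t=0$.

The set of points of $M'$ where $df$ is not an isometry is open and maps into that slice. So $df$ is singular on it, and hence the set is also closed in $M'$. If it were all of $M'$, then $M'$ would be closed in $M$ and equal to $M$, contradicting $\deg f\ne0$. So it is empty. Thus $f|_{M'}$ is a proper local isometry to a ball, and therefore an isometry. ∎

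## 4 Propagation of rigidity

In this section, we extend isometric sections across mean convex hypersurfaces. Testing the linearized scalar curvature against a weight is a familiar method (see for instance [BM]). Here the area condition controls the quadratic terms.

For a function $\varphi$ put $T_\varphi=(\operatorname{tr}\nabla^2\varphi)g-\nabla^2\varphi$. We call $\varphi$ *admissible* if
$$0<T_\varphi<\tfrac12(\operatorname{tr}T_\varphi)\,g .$$
This is an open convex condition on the Hessian. We use three properties.

**(A1)** Adding a positive semidefinite form to the Hessian preserves the condition. In particular, regularized maxima of admissible functions are admissible. A positive semidefinite Hessian of rank at least two satisfies the condition.

**(A2)** Regular level sets of an admissible function are strictly mean convex in the direction of the gradient. Conversely, let $\varphi$ be a function on a compact manifold that is admissible at its critical points and has strictly mean convex level sets elsewhere. Then $e^{C\varphi}$ is admissible for large $C$.

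Indeed, with $\nu=\nabla\varphi/|\nabla\varphi|$, the mean curvature is $T_\varphi(\nu,\nu)/|\nabla\varphi|$. Up to a positive factor, exponentiation adds $C|\nabla\varphi|^2(g-\nu\otimes\nu)$ to $T_\varphi$.

**(A3)** If $\varphi$ is admissible and a symmetric tensor $a$ has non-negative trace on all 2-planes, then $\langle a,T_\varphi\rangle\ge c|a|$ with a locally uniform $c>0$. The reason is that $2T_\varphi/\operatorname{tr}T_\varphi$ lies in the relative interior of the convex hull of the rank two projections.

**Lemma 4.1.** *Let $g'$ and $g$ be metrics near a point $o$ with $\Lambda^2g'\ge\Lambda^2g$ and $\operatorname{scal}_{g'}\ge\operatorname{scal}_g$. Let $\varphi$ be admissible for $g$, with $\varphi(o)=0$. If $g'=g$ on $\{\varphi>0\}$, then $g'=g$ near $o$.*

*Proof.* Write $g'=g(e^a\cdot,\cdot)$. The traces of $a$ on smooth fields of 2-planes are non-negative functions, and finitely many of them determine $a$. A non-negative smooth function $\psi$ locally satisfies $|\nabla\psi|^2\le C\psi$. Hence $|\nabla a|^2\le C|a|$ on a small coordinate ball around $o$, and therefore
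$$0\le\operatorname{scal}_{g'}-\operatorname{scal}_g\le\operatorname{div}\operatorname{div}a-\operatorname{tr}\nabla^2(\operatorname{tr}a)+C|a| .$$

Fix $\epsilon>0$ so small that $\varphi_1=\varphi-\epsilon|x|^2+s$ is admissible, where $s>0$ is a constant. Put $w=\max(\varphi_1,0)^3$. On the support of $a$ we have $\varphi_1\le s-\epsilon|x|^2$, so $wa$ has compact support for small $s$. Integration by parts and (A3) give
$$0\le\int-\langle a,T_w\rangle+Cw|a|\le(Cs-3c)\int\max(\varphi_1,0)^2\,|a| .$$
For small $s$ it follows that $a=0$ on $\{\varphi_1>0\}$, which contains $o$. ∎

**Proposition 4.2.** *Let $\Omega\subset N$ be an open ball with smooth boundary. Suppose $N\setminus\Omega$ has an admissible function whose maximum set is the boundary, as a regular level. If a competitor has an isometric section over a neighbourhood of $\overline\Omega$, it is an isometry.*

*Proof.* Perturb the function to an admissible Morse function $\varphi$. Its Hessian has at least two positive eigenvalues everywhere. So the sets $\Omega_s=\Omega\cup\{\varphi>s\}$ are connected for $s<\max\varphi$, and an isometric extension of the section to $\Omega_s$ is unique. Suppose the infimum $s$ of the values for which an extension exists is finite. By uniqueness the section extends to $\Omega_s$.

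Near a point $o$ of the level $s$, the set $\Omega_s$ is diffeomorphic to a half ball or to a connected cone. So the section has a limit at $o$, and $df$ is an isometry at the limit point. The local inverse of $f$ there agrees with the section on $\Omega_s$. By Lemma 4.1, applied to the pulled back metric, this local inverse is isometric near $o$.

The section thus extends continuously to $\overline{\Omega_s}$, and $f$ is a local isometry near its compact image. Hence $f$ is injective near that image. So the section extends beyond the level $s$, a contradiction. We obtain an isometric section over all of $N$. Its image is open and closed in $M$. ∎

## 5 Mean convex sweepouts with positive scalar curvature

In this section, we construct the metric outside the ball. We combine the surgery method of Gromov and Lawson [GL] with mean convex handle attachments in the spirit of Lawson and Michelsohn [LM].

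A compact Riemannian $n$-manifold with a twisted bundle is *good* if $\operatorname{scal}^V>0$ and it has an admissible function whose maximum set is the boundary, as a regular level. A metric and a connection on a closed $(n-1)$-manifold form a *positive pair* if $\operatorname{scal}^V>0$.

### 5.1 Gluing and surgery

**Lemma 5.1.** *Let two compact manifolds with $\operatorname{scal}^V>0$ and with admissible functions be glued along a hypersurface on which the metrics and connections agree. Suppose the hypersurface is a regular level of both functions, and both increase in the direction from the first piece into the second. Suppose the mean curvatures in this direction satisfy $h_1>h_2>0$.*

*Then the union has a smooth metric and connection with $\operatorname{scal}^V>0$, and an admissible function. Away from the hypersurface, the metric, the connection and the level sets are unchanged.*

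*Proof.* Write the metric as $ds^2+g_s$ near the hypersurface. Taking regularized maxima with suitable affine functions of $e^{Cs}$, we may assume that both functions depend only on $s$ near $s=0$. We make the connections constant in $s$ there by pulling them back under maps close to the identity with Lipschitz constant close to one.

As in [Mi], mollify $g_s$ in $s$. Use an even kernel $k_\epsilon$ that is supported in $[-\epsilon,\epsilon]$ and non-increasing in $|s|$. With $\vartheta(s)=\int_{-\infty}^sk_\epsilon$, the new scalar curvature on $|s|\le\epsilon$ is
$$(1-\vartheta)\operatorname{scal}_1+\vartheta\operatorname{scal}_2+2k_\epsilon\big(h_1-h_2+o(1)\big)+O\big(\vartheta(1-\vartheta)\big)+o(1).$$
Since $\vartheta(1-\vartheta)\le\epsilon k_\epsilon$, the inequality $\operatorname{scal}^V>0$ persists. The slices have mean curvature $(1-\vartheta)h_1+\vartheta h_2+o(1)>0$. At a fixed distance from $s=0$ the mollified metrics converge smoothly, so we can return to the original metric there. Finally, join the two functions by an increasing function of $s$ and apply (A2). ∎

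**Lemma 5.2.** *If the boundary of a good manifold is a positive pair, it can be replaced by any isotopic positive pair.*

*Proof.* Let $(g_s,\nabla_s)$, $s\in[0,1]$, be the isotopy. Consider the collar with metric $T^2ds^2+e^{2Cs}g_s$. For large $C$ its slices are strictly mean convex. As $T\to\infty$, their mean curvatures tend to zero and $\operatorname{scal}^V$ becomes positive. Attach the collar by Lemma 5.1 and rescale. ∎

Consider the normal sphere bundle of a closed submanifold $\Sigma$ of codimension $q\ge3$. A *thin pair* on it is a connection metric with sufficiently small round fibres, together with a connection on $V$ pulled back from $\Sigma$. All thin pairs are positive and isotopic. Small distance tubes around $\Sigma$ are positive pairs isotopic to thin ones [GL]. The curvature of $V$ plays no role here, since it stays bounded while the scalar curvature of the fibres blows up.

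**Lemma 5.3.** *Let $X$ be good and let $\Sigma$ be a closed interior submanifold of codimension $q\ge3$. Let $U$ be good, with boundary a positive pair isotopic to a thin pair of $\Sigma$. Then replacing a tubular neighbourhood of $\Sigma$ by $U$ yields a good manifold with the same boundary pair as $X$.*

*Proof.* Let $d$ be the distance to $\Sigma$. Up to $O(1)$, the Hessian of $d$ is $1/d$ times a projection of rank $q-1$. Up to $O(1/d)$, the eigenvalues of $T_{\log d}$ are $d^{-2}(q-1)$, $d^{-2}(q-2)$ and $d^{-2}(q-3)$, and its trace is $d^{-2}(n-1)(q-2)$. Since $n\ge5$, this leading term satisfies the non-strict admissibility inequalities. So for large $C$ the function $\psi=\log d+Cd$ is admissible near $\Sigma$.

Extend $\psi$ so that it vanishes near $\partial X$, and let $\varphi$ be the admissible function of $X$. Then $\varphi+\epsilon\psi$ is admissible on $X\setminus\Sigma$ for small $\epsilon$.

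Take a cut-off function $\chi$ that equals one on $[-1,\infty)$ and zero on $(-\infty,-2]$. Replace the function by $\chi(\epsilon'\psi)\varphi+\epsilon\psi$, with $\epsilon'\ll\epsilon$. In the transition region, its gradient and Hessian differ from those of $\epsilon\log d$ by $o(1/d)$ and $o(1/d^2)$ as $\epsilon'\to0$. So the level sets remain strictly mean convex. The new function depends only on $d$ for $d\le d_0$, with some small $d_0$.

There we replace the metric $dd^2+g_d$ by $v^{-1}dd^2+g_d$, where $0<v(d)\le1$. The mean curvature $h_d$ of the tubes becomes $\sqrt v\,h_d>0$. The new value of $\operatorname{scal}^V$ is at least
$$\operatorname{scal}^V+(1-v)(\operatorname{scal}_{g_d}-\operatorname{scal})-h_dv' .$$
We have $\operatorname{scal}_{g_d}-\operatorname{scal}\ge c/d^2$ and $h_d\le C/d$. On $[d_1,d_0]$ take
$$1-v=(1-v_1)(d_1/d)^{c/C},$$
cut off near $d_0$. For a fixed small $d_1$, the expression above is positive for all $v_1\in(0,1)$.

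By Lemma 5.2 we may assume that $\partial U$ is the tube $\{d=d_1\}$. For small $v_1$, Lemma 5.1 applies. ∎

For $1\le a\le n-3$, the manifold $D^{a+1}\times S^{n-a-1}$ with a small sphere factor, a flat bundle and the function $|x|^2$ is good. So good manifolds remain good under surgeries on such spheres $S^a$, provided $V$ extends over the trace. We call these surgeries *allowed*.

### 5.2 The bordism argument

We use the following known results.

- **[GL]** Let $N$ be closed and simply connected with $n\ge5$, and let $N'$ be connected. Suppose they are spin bordant, or that $N$ is non-spin and they are orientedly bordant. Then $N$ arises from $N'$ by surgeries on spheres $S^a$ with $1\le a\le n-3$. (The bordism can be taken simply connected, so its 1-handles can be traded for 3-handles.)
- **[St], [KS]** Every spin bordism class with vanishing Hitchin invariant contains an $\mathbb HP^2$-bundle over a closed spin manifold with structure group $PSp(3)$.
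- **[Fü]** Every oriented bordism class of positive dimension contains a $\mathbb CP^2$-bundle over a closed oriented manifold with structure group $U(3)\rtimes\mathbb Z_2$, where $\mathbb Z_2$ acts by conjugation.

**Proposition 5.4.** *Let $N$ be closed and simply connected with $n\ge5$, and suppose it admits positive scalar curvature. Then the complement of an open ball in $N$ has a good structure whose boundary is a round sphere with a flat bundle.*

*Proof.* For $S^n$ take a small geodesic ball. If $N$ is null-bordant, it arises from $S^n$ by allowed surgeries. In the non-spin case we use a twisted bundle on the null-bordism for this.

Otherwise $N$ is bordant to a bundle $E\to Y$ with fibre $\mathbb HP^2$ in the spin case and $\mathbb CP^2$ in the non-spin case. Put $b=\dim Y$. Since $\Omega_6^{SO}=\Omega_7^{SO}=0$, in the non-spin case $b=1$ or $b\ge4$. We first give the construction without $V$, which settles the spin case.

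*Step 1: $E=T\cup U$, where $T$ is a tube around a submanifold $\Sigma$ of codimension at least three and $U$ is as in Lemma 5.3.*

If $b\le3$, the bundle has a section $\Sigma$. Let $U$ be the subbundle whose fibre is a thin tube around the projective line opposite to the section. Give it a connection metric with small fibres. The fibrewise squared distance to that line shows that $U$ is good, by (A1) and (A2). The boundary fibres are distance spheres in the projective plane. These have positive scalar curvature for all radii, and after rescaling they become round as the radius tends to zero. So $\partial U$ is isotopic to a thin pair.

If $b\ge4$, make $Y$ connected by surgery. Choose a circle in $Y$ that generates the monodromy in the component group of the structure group. Let $\Sigma$ be its preimage, and let $Y_0$ be the complement of a tube around the circle.

Build $Y_0$ from its boundary without 0-handles. Each 1-handle closes up to a circle over which the bundle is trivial. Surgery on these circles replaces the 1-handles by $(b-2)$-handles and preserves the bordism class. Turning the decomposition upside down gives a Morse function on $Y_0$ that is maximal on the boundary and has indices at most $b-2$.

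Choose a metric on $Y_0$ for which the negative eigenvalues of the Hessian at the critical points are very small. A conformal change by a large exponential of the function makes all regular levels strictly mean convex. Let $U$ be the preimage of $Y_0$, with a connection metric with small fibres. It is good by (A2). Its boundary is isotopic to a product $\Sigma\times S^{b-2}$ in which $\Sigma$ has small fibres. Shrinking the sphere gives a thin pair.

*Step 2: surgery.* The double of $T$ is null-bordant. Perform surgeries on 0- and 1-spheres inside its second half, turning that half into a manifold $T'$. We arrange that $N_0=T\cup T'$ is connected and simply connected, and that it is spin exactly if $N$ is. Then $N_1=U\cup T'$ is connected and bordant to $E$. Remove a ball from $T'$.

Now $N_0$ arises from $S^n$ by allowed surgeries. The manifold $N_1$ arises from $N_0$ by Lemma 5.3, and $N$ arises from $N_1$ by allowed surgeries. None of these operations meets the ball.

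*Step 3: the bundle $V$ in the non-spin case.* Glue the null-bordism of $N_0$ and the trace from $N_1$ to $N$ along $T'$. Their tangent bundles form an oriented bundle $\xi$, which restricts to $TE\oplus\mathbb R$ on $T\cup U\cong E$. By (T) there is a bundle $V$ twisted by $\xi$ with
$$\operatorname{ch}V=\operatorname{rk}(V)\,\hat A(\xi)^{-1}.$$
It extends over all traces and is trivial on the initial sphere. We must check that Step 1 holds with $V|_E$.

Pass to the double cover of $Y$ on which the structure group is $U(3)$. Let $L$ be the twisted line bundle $\mathcal O(1)^{1/2}$. By the Leray–Hirsch theorem,
$$\operatorname{ch}V=a_-\operatorname{ch}L^{-1}+a_+\operatorname{ch}L+a\operatorname{ch}L^3$$
with classes $a_\pm$ and $a$ from the base. Multiply by the vertical $\hat A$-class and integrate over the fibres. The left side gives zero. The bundles $L^{\pm1}$ have zero fibrewise index, while the index of $L^3$ has rank one. Hence $a=0$.

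The deck transformation exchanges the two remaining terms. By (T), after passing to a multiple, $V|_E$ is the push-forward of $L\otimes V'$ for a twisted bundle $V'$ on the base.

Use the homogeneous connection on $L$. On the Fubini–Study fibre we have $\operatorname{scal}=24$ and $4\|R^L\|=8$. So $\operatorname{scal}^V>0$ when the fibres are small. For $b\ge4$, choose the connection over $T$ to be pulled back from $\Sigma$. Then Step 1 is unchanged.

For $b=1$, the boundary fibre of $U$ is a nearly collapsed Berger sphere, with $\operatorname{scal}$ close to $8$ and $4\|R^L\|$ close to $4$. In the radial trivialization over the fibres of $T$, scale the connection form to zero. This preserves positivity, and the isotopy of Step 1 then applies. ∎

## 6 Proofs of Theorems C and A

In this section, we show that negative scalar curvature at one point destroys extremality, and then assemble the results.

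*Proof of Theorem C.* Let $O$ be an open ball on which $\operatorname{scal}_g\le-c<0$, and put $K=N\setminus O$. Choose a Morse function with all critical points in $O$, and let $X$ be its gradient. Every point of $K$ is the centre of a flow box, with coordinates $(y,\tau)$ and $X=\partial_\tau$, whose two ends lie in $O$.

Sum the forms $\sum dy_i^2$ over finitely many boxes, with cut-offs in $y$ and with cut-offs in $\tau$ that vary only inside $O$. We obtain a semidefinite form $g^\perp$. On a neighbourhood $U$ of $K$, it is $X$-invariant and has kernel $\mathbb RX$. After shrinking $U$, choose a 1-form $\vartheta$ with $\vartheta(X)=1$ and extend $\vartheta^2+g^\perp$ to a metric $g_1$ on $N$.

Let $\chi\colon N\to[-\frac12,1]$ equal $-\frac12$ near $K$ and $1$ outside a compact subset of $U$. For large $R$ put $a=R^\chi$ and
$$g_R=a^2\vartheta^2+R^2g^\perp\ \text{ on }U,\qquad g_R=R^2g_1\ \text{ elsewhere}.$$
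Then $\Lambda^2g_R\ge R\,\Lambda^2g_1$. On $U$ the metric is locally a Riemannian submersion with one-dimensional fibres. O'Neill's formula gives $\operatorname{scal}_{g_R}=O(R^{-2}\log^2R)$.

Now take flow boxes centred on $K$ that are long enough to leave $U$. In each box let $s=\int_0^\tau a\,d\tau$ be the arclength. For large $R$, the set $|s|\le1$ lies in $U$. There $a=O(\log R)$, because $|\partial_\tau a|\le Ca\log R$. So the first and second coordinate derivatives of $s$ are $O(\log^2R)$.

Choose $\psi_R$ supported in $[-1,1]$, with bounded second derivative, such that
$$\psi_R''\le-1\ \text{ for }|s|\le R^{-1/2},\qquad |\psi_R|+|\psi_R'|+\max(\psi_R'',0)=O(R^{-1/2}).$$
Let $v=\sum\zeta(y)\psi_R(s)$, summed over finitely many boxes with cut-offs $\zeta\ge0$. We choose them so that every point of $K$ has $\zeta=1$ and $|s|\le R^{-1/2}$ in some box.

Horizontal unit vectors have coordinate length $O(1/R)$. Hence $v$ and $|\nabla v|$ tend to zero, and
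$$\operatorname{tr}\nabla^2v=\sum\zeta\,\psi_R''(s)+o(1).$$
The metric $g'=e^{2Cv}g_R$ therefore has scalar curvature at least $2(n-1)C-o(1)$ on $K$, and at least $-o(1)$ everywhere. Take first $C$ and then $R$ large. ∎

*Proof of Theorem A.* Clearly (2) implies (1). By Theorem C, an area-rigid metric has $\operatorname{scal}\ge0$. It is not scalar-flat, since otherwise it could be scaled up. So it is conformal to a metric of positive scalar curvature, and (1) implies (3).

Assume (3), and let $X$ be the good manifold of Proposition 5.4. Rescale it so that its boundary has radius $r(6\ell+1)$. As $\eta\to0$, this radius tends to one and $h(6\ell+1)$ tends to zero. So for small $\eta$, Lemma 5.1 lets us attach the part $1\le t\le6\ell+1$ of the neck, with the function $-t$. Adding $B(1)$ gives a metric on $N$ with $\operatorname{scal}\ge\operatorname{scal}^V>0$. It contains $B$, and $N\setminus B(1)$ is good.

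By Theorem 3.1, every competitor has an isometric section over $B(\ell)$. By Proposition 4.2, it is an isometry. ∎

## References

- [BG] R. Bettiol, M. J. Goodman, *Extremality and rigidity for scalar curvature in dimension four*, arXiv:2205.00543.
- [BM] S. Brendle, F. C. Marques, *Scalar curvature rigidity of geodesic balls in $S^n$*, arXiv:1005.2782.
- [CLTZ] S. Cecchini, S. Lockman, T. Tony, R. Zeidler, *Scalar curvature rigidity for compact symmetric spaces*, arXiv:2612.31341.
- [CZ] S. Cecchini, R. Zeidler, *Scalar and mean curvature comparison via the Dirac operator*, arXiv:2103.06833.
- [Fü] S. Führing, *Bordism and projective space bundles*, arXiv:2006.15394.
- [GL] M. Gromov, H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980).
- [Gr] M. Gromov, *A dozen problems, questions and conjectures about positive scalar curvature*, arXiv:1710.05946.
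- [GS1] S. Goette, U. Semmelmann, *Scalar curvature estimates for compact symmetric spaces*, Differential Geom. Appl. 16 (2002).
- [GS2] S. Goette, U. Semmelmann, *Spin$^c$ structures and scalar curvature estimates*, Ann. Global Anal. Geom. 20 (2001).
- [KS] M. Kreck, S. Stolz, *$\mathbb HP^2$-bundles and elliptic homology*, Acta Math. 171 (1993).
- [Li] M. Listing, *Scalar curvature and vector bundles*, arXiv:1202.4325.
- [Ll] M. Llarull, *Sharp estimates and the Dirac operator*, Math. Ann. 310 (1998).
- [LM] H. B. Lawson, M.-L. Michelsohn, *Embedding and surrounding with positive mean curvature*, Invent. Math. 77 (1984).
- [LSW] Y. Li, G. Su, X. Wang, *Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization*, Sci. China Math. 67 (2024).
- [Mi] P. Miao, *Positive mass theorem on manifolds admitting corners along a hypersurface*, Adv. Theor. Math. Phys. 6 (2002).
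- [RT] O. Riedler, T. Tony, *Scalar-rigid submersions are Riemannian products*, arXiv:2601.14117.
- [St] S. Stolz, *Simply connected manifolds of positive scalar curvature*, Ann. of Math. 136 (1992).
- [To] T. Tony, *Scalar curvature rigidity and the higher mapping degree*, arXiv:2402.05834.
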